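# The ant on a critical branching random walk in dimension eight

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the trace of a critical branching random walk in its critical dimension, eight. Across genealogical distance $N$, the graph distance, the effective resistance and the number of cut edges are asymptotic to constant multiples of $N(\log N)^{-1/2}$, $N(\log N)^{-1}$ and $N(\log N)^{-2}$. We deduce that simple random walk on the trace of a tree with $n$ vertices converges, on the time scale $n^{3/2}/\log n$, to Brownian motion on the integrated super-Brownian excursion. The same limit holds without the logarithm in every dimension $d\ge9$. It was previously known for $d>14$.

## 1. Introduction

Let $\mu$ be an aperiodic offspring law with mean one, variance $\sigma^2>0$ and a finite exponential moment. "GW tree" means a Galton–Watson tree with this law, and $T_n$ is a GW tree conditioned to have $n$ vertices. A tree $T$ is embedded by a map $X:T\to\mathbb Z^d$ that sends the root to $0$ and has independent simple random walk increments on the edges. Its *trace* is the subgraph of $\mathbb Z^d$ formed by the images of the edges, without multiplicities.

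For $u,v\in T$ define:

- $\mathsf D_T(u,v)$, the graph distance between $X_u$ and $X_v$ in the trace;
- $\mathsf R_T(u,v)$, the effective resistance between them in the trace;
- $\mathsf K_T(u,v)$, the number of *cut edges* on the path $[u,v]$, meaning edges $e$ for which the two components of $T-e$ have disjoint images.

These are pseudometrics, and $\mathsf K_T\le\mathsf R_T\le\mathsf D_T\le d_T$, where $d_T$ is the tree distance. They can only increase when $T$ is replaced by a subtree. The letter $\rho$ denotes any one of them.

### Previous results

Ben Arous, Cabezas and Fribergh [2] proved, under the same assumptions on $\mu$ and for $d>14$, that the walk on the trace of $T_n$ converges to $B^{\rm ISE}$. This is the Brownian motion on the integrated super-Brownian excursion, constructed by Croydon [5] for $d\ge 8$. Analogous limits are now known for lattice trees [3] and percolation [4, 8], in regimes strictly above their critical dimensions.

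In dimension eight, Baran [1] showed that a one-sided and a two-sided branching random walk avoid each other with probability of order $1/\log n$. She lists as further problems the case of two two-sided walks, intersections of walks started far apart, and the growth of the resistance [1, §1.1]. For the related oriented model in its critical dimension, Járai and Mata López [11] proved a resistance bound $O(N\log^{-\xi}N)$ for some $\xi>0$.

### New results

A *bush* is a tree whose root has $k$ children with probability $(k+1)\mu(k+1)$, each child starting an independent GW tree. The *comb* $\mathcal C_N$ is a path $s_0,\dots,s_N$, called the spine, with independent bushes rooted at $s_0,\dots,s_{N-1}$. It is an initial piece of the GW tree conditioned to survive. Put

$$\psi_\rho(N)=N^{-1}\,\mathbb E\,\rho_{\mathcal C_N}(s_0,s_N),\qquad q_N=\mathbb P\big(\{s_{N-1},s_N\}\text{ is a cut edge of }\mathcal C_{2N}\big).$$

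Thus $q_N$ is the non-intersection probability of two two-sided branching random walks started at neighbouring sites and truncated along their spines.

**Theorem 1.** Let $d=8$. There are constants $c,c_\rho>0$ such that

$$\psi_\rho(N)=c_\rho(\log N)^{-\gamma_\rho}\big(1+O((\log N)^{-c})\big),\qquad \gamma_{\mathsf D}=\tfrac12,\quad\gamma_{\mathsf R}=1,\quad\gamma_{\mathsf K}=2.$$

Moreover $q_N\sim c_{\mathsf K}(\log N)^{-2}$. If $d\ge9$, each $\psi_\rho(N)$ has a positive limit.

**Theorem 2.** Let $d\ge8$ and $N=\lfloor\sqrt n\rfloor$. Then, in probability,

$$\frac1N\max_{u,v\in T_n}\left|\frac{\rho_{T_n}(u,v)}{\psi_\rho(N)}-d_{T_n}(u,v)\right|\longrightarrow0 .$$

**Theorem 3.** Let $\mathcal X^n$ be simple random walk on the trace of $T_n$, started at $0$. Put $t_n=n^{3/2}/\log n$ if $d=8$, and $t_n=n^{3/2}$ if $d\ge9$. There are $c_1,c_2>0$ such that, under the annealed law and locally uniformly in time,

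$$\big(n^{-1/4}\mathcal X^n_{\lfloor t\,t_n\rfloor}\big)_{t\ge0}\Longrightarrow\big(c_1B^{\rm ISE}_{c_2t}\big)_{t\ge0}.$$

### Method

The plan comes from Croydon and Shiraishi's work [7] on the range of a four-dimensional random walk. At the critical dimension, loops change the resistance only by a deterministic slowly varying factor, and resistance-form theory [6] then gives the limit of the walk. To find that factor we compare lengths $N$ and $2N$, as Shiraishi [14] and Shiraishi and Watanabe [15] do for random walk. Our intersection estimates use Lawler's idea [12] of dividing an expected number of intersections by a concentrated Green's function sum; see also [1].

For the four-dimensional random walk all three exponents equal $1/2$. Here a loop consists of a piece of the spine together with a detour through two bushes. The detour has comparable length and affects the three metrics differently.

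## 2. Preliminaries

Throughout, $d\ge8$, $N$ is large and $\lambda=\log N$. Constants $c,C$ depend only on $\mu$ and $d$. We write $\psi=\psi_\rho$, and $p_t$ is the simple random walk kernel. We use the following standard facts.

* $p_t(x)\le Ct^{-d/2}e^{-c|x|^2/t}$. For $d=8$ and $x$ of the correct parity, $p_t(x)=2c_8t^{-4}e^{-4|x|^2/t}+O(t^{-5})$, where $c_8=(4/\pi)^4$.
* The size of generation $l$ of a GW tree has mean $1$ and variance $\sigma^2l$, and is positive with probability at most $C/l$. The tree has $n$ vertices with probability asymptotic to $cn^{-3/2}$.
* (Many-to-one.) The expectation of a sum over generation $l$ of a GW tree equals the expectation for a tree with a marked ancestral path of length $l$. The last vertex of this path carries a GW tree and the others carry bushes, all independent. Each marked child has uniform rank among its siblings, so its mean number of later siblings is $\sigma^2/2$.

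Every positive generation of a bush has mean size $\sigma^2$. Set

$$\kappa=\sigma^4c_8/12 .$$

A *collision* is a pair $(u,v)$ with $X_u=X_v$. Let $\Lambda(T)$ be the maximum of $d_T(u,v)$ over collisions.

Let $T[u,v]$ consist of the path $[u,v]$ and everything attached to its interior vertices. Put $\bar\rho(u,v)=\rho_{T[u,v]}(u,v)$. Then $\rho_T\le\bar\rho$, and $\bar\rho(u,v)\le\bar\rho(u,z)+\bar\rho(z,v)$ for $z\in[u,v]$.

**Types.** Split $\mathcal C_{2N}$ at $o=s_N$ into two copies of $\mathcal C_N$, called $A\ni s_0$ and $B\ni s_{2N}$. A pair $(u,v)\in A\times B$ has *type* $\mathbf t=(i,h,j,k)$ if $u$ is at height $h$ above $s_{N-i}$ and $v$ is at height $k$ above $s_{N+j}$. Its tree distance is $|\mathbf t|=i+h+j+k$.

For a set $W$ of types, $J_W$ counts collisions with type in $W$. Then $\mathbb EJ_W=\sum_{\mathbf t\in W}w(\mathbf t)$, where $w(\mathbf t)\le Cp_{|\mathbf t|}(0)$ always, and $w(\mathbf t)=\sigma^4p_{|\mathbf t|}(0)$ if $h,k\ge1$.

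For $h,k\ge1$ define probability laws on combs with two marked vertices by

$$Q^0_{\mathbf t}[F]=\sigma^{-4}\,\mathbb E\sum_{(u,v)\text{ of type }\mathbf t}F(u,v),\qquad Q_{\mathbf t}=Q^0_{\mathbf t}(\,\cdot\mid X_u=X_v).$$

The second law is used only for even $|\mathbf t|$. Under $Q^0_{\mathbf t}$ there is a *skeleton*, consisting of the spine and two arms ending at $u$ and $v$. Independent GW trees are attached to it, and their number at each vertex has bounded second moment. Skeleton vertices of degree two carry independent bushes.

Under $Q_{\mathbf t}$ the increments along $[u,v]$ form a bridge. If we ignore $g$ of these increments, all the remaining data have density at most

$$\sup_xp_g(x)/p_{|\mathbf t|}(0)\le C(|\mathbf t|/g)^{d/2}\tag{1}$$

with respect to their law under $Q^0_{\mathbf t}$.

## 3. Gluing two traces

For $\alpha,\beta\ge0$ define

$$\Delta_{\mathsf D}(\alpha,\beta)=(\alpha-\beta)_+,\qquad\Delta_{\mathsf R}(\alpha,\beta)=\frac{\alpha^2}{\alpha+\beta},\qquad\Delta_{\mathsf K}(\alpha,\beta)=\alpha,$$

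with $\Delta_{\mathsf R}(0,0)=0$. These functions are Lipschitz and homogeneous of degree one. They give the saving when an arc of length $\alpha$ is bypassed by an arc of length $\beta$.

**Lemma 4.** Let a finite embedded tree $T$ be the union of subtrees $A,B$ with one common vertex $o$. Let $x,u\in A$ and $y,v\in B$, with $X_u=X_v$. Suppose that every collision $(u',v')\in A\times B$ satisfies

$$\rho_A(u',o)\vee\rho_B(v',o)\le\delta\qquad\text{or}\qquad\rho_A(u',u)\vee\rho_B(v',v)\le\delta .$$

Put $\alpha_A=\frac12(\rho_A(x,o)+\rho_A(u,o)-\rho_A(x,u))$ and $\beta_A=\rho_A(u,o)-\alpha_A$. Define $\alpha_B,\beta_B$ likewise from $y,v$. Then

$$\rho_A(x,o)+\rho_B(o,y)-\rho_T(x,y)=\Delta_\rho(\alpha_A+\alpha_B,\beta_A+\beta_B)+O(\delta+1).$$

In particular, if $u=v=o$ the left side is $O(\delta+1)$.

*Proof.* First let $\rho=\mathsf K$. A cut edge of $A$ on $[o,x]$ fails to be a cut edge of $T$ exactly when it lies on $[o,u']$ for some collision $(u',v')\in A\times B$. The number of such edges is the maximum over these $u'$ of $\frac12(\mathsf K_A(x,o)+\mathsf K_A(u',o)-\mathsf K_A(x,u'))$. This lies in $[\alpha_A,\alpha_A+\delta]$. The same holds in $B$.

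Now let $\rho\in\{\mathsf D,\mathsf R\}$. Take disjoint copies of the traces of $A$ and $B$. Glue them at $X_o$ and at $X_u=X_v$ to obtain a multigraph $G'$. Seen from its three terminals, each trace is equivalent to a star; for resistance this is network reduction followed by the star–triangle transformation. Hence the formula holds without error if $\rho_T$ is replaced by $\rho_{G'}$. The trace $G$ of $T$ arises from $G'$ by identifying the remaining common vertices and merging duplicate edges. We compare $\rho_G$ with $\rho_{G'}$.

Let $f$ on $G'$ be the distance from $x$, or the voltage of the unit current between $x$ and $y$. Normalize it so that $f(x)=0$ and $f(y)=\rho_{G'}(x,y)$. In both cases $f$ is 1-Lipschitz for $\rho_{G'}$. Let $I$ be the union of the intervals of radius $\delta$ about $f(o)$ and $f(u)$, and set

$$\tilde f(z)=\operatorname{Leb}\big([0,f(z)]\setminus I\big).$$

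The function $\tilde f$ agrees at identified vertices, so it is defined on $G$. Also $\tilde f(y)\ge\rho_{G'}(x,y)-4\delta$.

For distance, $\tilde f$ is 1-Lipschitz on $G$. For resistance, its increments have the same sign as those of $f$ and are no larger. The Dirichlet energies therefore satisfy

$$\mathcal E_G(\tilde f,\tilde f)\le\mathcal E_{G'}(f,\tilde f)=\tilde f(y).$$

In both cases $\rho_G(x,y)\ge\tilde f(y)$.

Conversely, $\mathsf D_G\le\mathsf D_{G'}$. For resistance, push the unit current from $G'$ to $G$. Its energy increases by at most its original energy on duplicate edges. On such an edge, the interval spanned by $f$ lies within distance one of $I$. The total current across each level of $f$ is one, so the energy on these edges is at most $4\delta+4$. ∎

**Corollary 5.** Suppose $\bar\rho\le a\,d_T+b$ on $T$, and put $\delta=a\Lambda(T)+b+1$. For all $x,y\in T$ and $z\in[x,y]$,

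$$\rho_T(x,y)=\bar\rho(x,y)+O(\delta)=\rho_T(x,z)+\rho_T(z,y)+O(\delta).$$

*Proof.* When $T$ is split at a vertex $o$, both members of a collision between the two parts lie within tree distance $\Lambda(T)$ of $o$. So Lemma 4 applies with $u=v=o$. Splitting at $z$, and using monotonicity and the triangle inequality, gives the second approximation. For the first, remove everything beyond $y$ and then everything beyond $x$. These removals do not change $\bar\rho$ on the remaining tree. ∎

## 4. Upper bounds on intersections

In this section $d=8$, except in Corollary 8.

For a pair $(u,v)$, write $u_a$ and $v_b$ for the ancestors $a$ and $b$ generations back. Let $r_a$ be the number of children of $u_a$ that come after $u_{a-1}$. Let $V_{b,s}$ be the set of descendants of $v_b$, $s$ generations later, outside the subtree rooted at $v_{b-1}$. If $h,k>H$, define

$$\Gamma_H(u,v)=\sum_{a,b,s,t=1}^Hr_a\sum_{v'\in V_{b,s}}p_t(X_{v'}-X_{u_a}).$$

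**Lemma 6.** There is $C_0$ such that, for large $H$ and all types with $h,k>H$ and $|\mathbf t|\ge4H$,

$$Q_{\mathbf t}\big(\Gamma_H<\kappa\log H-C_0(\log H)^{19/20}\big)\le C(\log H)^{-2}.$$

*Proof.* By (1), we may replace $S_a=X_{u_a}-X_u$ and $S'_b=X_{v_b}-X_v$, for $a,b\le H$, by independent simple random walks. Let $\mathcal G_m$ be generated by their first $m$ steps, by $r_1,\dots,r_m$, and by the embedded bushes at $v_1,\dots,v_m$.

Put $M=(\log H)^{1/20}$ and $g=\lceil10\log_2\log H\rceil$. For $g\le q\le\log_2H-1$, let $Y_q$ be the part of $\Gamma_H$ in which

$$2^q\le a+b+s+t<2^{q+1},\qquad\min(a,b,s,t)\ge2^q/M .$$

Put $m=2^{q+1-g}$, so that $m<2^q/M$. Summing over these indices,

$$\mathbb E[Y_q\mid\mathcal G_m]=\frac{\sigma^4}2\sum p_{a+b+s+t-2m}(S'_m-S_m).$$

There are $\frac{l^3}6(1+O(1/M))$ admissible quadruples with sum $l$, and only even $l$ contribute. On the event $E_q=\{|S'_m-S_m|^2\le m\log^2H\}$, the local limit theorem therefore gives

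$$\mathbb E[Y_q\mid\mathcal G_m]=\kappa\log2+O(1/M).$$

Bounding the sum over $t$ uniformly gives

$$Y_q\le C(M2^{-q})^3\Big(\sum_{m<a\le2^{q+1}}r_a\Big)\Big(\sum_{m<b\le2^{q+1}}\ \sum_{s\le2^{q+1}}|V_{b,s}|\Big).$$

The two sums are independent of each other and of $\mathcal G_m$, with $L^2$ norms $O(2^q)$ and $O(2^{2q})$. Thus $\mathbb E[Y_q^2\mid\mathcal G_m]\le CM^6$, and truncating $Y_q$ at $M^7$ changes its conditional mean by $O(1/M)$.

Since $Y_{q-g}$ is $\mathcal G_m$-measurable, Azuma's inequality applies to the truncated variables in each residue class of $q$ modulo $g$. Their sum falls below the sum of their conditional means by more than $(\log H)/(gM)$ with probability at most $\exp(-c(\log H)/(gM^{16}))$. Also $\mathbb P(E_q^c)\le Ce^{-c\log^2H}$.

A union bound gives $\Gamma_H\ge\kappa\log H-C(\log H)/M-Cg$, except with probability $O((\log H)^{-2})$. ∎

**Exploration.** First reveal $B$ and the spine of $A$, with their embeddings. Then visit the bushes of $A$ one at a time, each in depth-first order. Write $\preceq$ for the resulting order. On reaching $u$, the available information $\mathcal F_u$ includes the positions of the visited vertices, including $u$, and the offspring numbers of the vertices strictly before $u$. The unexplored subtrees are independent embedded GW trees.

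Let $W^H$ be the set of types obtained from those of $W$ by changing each of $h,k$ by at most $H$.

**Proposition 7.** If $H$ is large and all types in $W$ have $h,k>H$ and $|\mathbf t|\ge4H$, then

$$\mathbb P(J_W>0)\le\big(1+C(\log H)^{-1/20}\big)\frac{\mathbb EJ_{W^H}}{\kappa\log H}.$$

*Proof.* Call a collision with type in $W$ *good* if $\Gamma_H\ge\kappa_H:=\kappa\log H-C_0(\log H)^{19/20}$. Stop the exploration at the first $u$ that belongs to a good collision $(u,v)$. This is a stopping time.

Given $\mathcal F_u$, the quantity $\Gamma_H(u,v)$ is the expected number of collisions in a certain family of pairs $(u',v')$ with $u'$ unexplored. These pairs have types $(i,h-a+t,j,k-b+s)\in W^H$. Hence

$$\mathbb EJ_{W^H}\ge\kappa_H\,\mathbb P(\text{a good collision exists}).$$

By Lemma 6, the expected number of collisions with type in $W$ that are not good is at most $C(\log H)^{-2}\,\mathbb EJ_W$. ∎

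**Corollary 8.** Let $d\ge8$ and $r\ge1$. The expected number of bushes of $A$ having a collision with $B$ at tree distance in $[r,2r)$ is at most

$$C\min(1,N/r)\times\begin{cases}1/\log(2r),&d=8,\\ r^{-1/2},&d\ge9.\end{cases}$$

*Proof.* There are $O(r\wedge N)$ relevant values of $i$. Each has $O(r^3)$ relevant types, of weight $O(r^{-d/2})$. This proves the case $d\ge9$. For $d=8$, fix $i$ and take $H=\lfloor\sqrt r\rfloor$. The types with $\min(h,k)\le H$ have total weight $O(r^{-1/2})$. Apply Proposition 7 to the others. ∎

**Lemma 9.** Form $T$ by attaching independent GW trees to a fixed tree with at most $N$ vertices. Assume that the number attached at each vertex has second moment $O(1)$, and embed $T$ with independent increments. Then

$$\mathbb P\big(\Lambda(T)>N\lambda^{-1/8}\big)\le C\lambda^{-1/8}.$$

*Proof.* First consider two independent GW trees whose roots are joined by a path of $g\ge3$ edges. For large $M$, the probability of a collision between their generations in $[M,2M)$ is at most

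$$CM^2g^{-4}/\log M.\tag{2}$$

To see this, take two bushes with $i+j=g-2$ in a long comb. With probability bounded below both roots have children, and their first children start such a pair of trees. Now apply Proposition 7 with $M<h,k\le2M$ and $H=\lfloor M/2\rfloor$.

Put $\epsilon=\lambda^{-1/8}$ and $M=\lceil\sqrt N\rceil$. The *depth* of a vertex is its distance from the fixed tree. Except with probability $C\epsilon$, all depths are at most $N/\epsilon$. The number of vertices at any one such depth has second moment at most $CN^2/\epsilon$.

Consider pairs at these depths with $d_T(u,v)>\epsilon N$. Call a pair *degenerate* if one member has depth less than $2M$, or if both lie in the same GW tree and one is within $2M$ of their last common ancestor. The expected number of degenerate pairs is $O(MN^3\epsilon^{-2})$. Each collides with probability $O((\epsilon N)^{-4})$, so their total contribution is $o(\epsilon)$.

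For any other pair, choose ancestors $u^*,v^*$ whose depths are multiples of $M$ and whose distances from $u,v$ lie in $[M,2M)$. Neither is an ancestor of the other, and $d_T(u^*,v^*)\ge\epsilon N/2$. The expected number of possible pairs $(u^*,v^*)$ is at most $C(N/(\epsilon M))^2N^2/\epsilon$. By the branching property and (2), their total contribution is at most $C\epsilon^{-7}/\lambda=C\epsilon$. ∎

## 5. Regularity and slow variation

In this section $d\ge8$.

**Lemma 10.** We have $\psi(N)\ge q_N\ge c\lambda^{-C}$. If $d\ge9$, then $q_N\ge c$.

*Proof.* Around any spine edge, $\mathcal C_N$ can be extended to a copy of $\mathcal C_{2N}$ in which that edge is $\{s_{N-1},s_N\}$. So $\psi(N)\ge\psi_{\mathsf K}(N)\ge q_N$.

Translate so that $X_o=0$. Let $E$ be the event that $X(B)$ avoids the image of the spine of $A\setminus\{o\}$. We claim that $\mathbb P(E)\ge c$. Note that a bush has positive probability of being mapped into any prescribed lattice edge at its root.

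Fix $K$. Require the first $K$ spine steps from $o$ to be $e_1$ in $A$ and $-e_1$ in $B$. Require also that the first $K$ bushes of $B$ stay in the segment $[-Ke_1,0]$. This has positive probability, independent of $N$. Given these requirements, the expected number of collisions violating $E$ is at most

$$C\sum_t(K+t)^2\sup_{|x|\ge K}p_t(x)\le CK^{-2}.$$

A large $K$ proves the claim.

Given $B$ and the spine of $A$, with their embeddings, the bushes of $A$ hit $X(B)$ independently, with probabilities $\pi_i$. On $E$ we have $\pi_i\le1-c$, because a bush can be mapped into the image of a spine edge of $A\setminus\{o\}$. By Jensen's inequality,

$$q_N\ge\mathbb E\big[1_Ee^{-C\sum\pi_i}\big]\ge\mathbb P(E)\exp\Big(-C\,\mathbb E\sum_i\pi_i\,\Big/\,\mathbb P(E)\Big).$$

Summing Corollary 8 over dyadic $r$ bounds $\mathbb E\sum\pi_i$ by $C\log\lambda$ if $d=8$, and by $C$ if $d\ge9$. ∎

Let $\bar\rho_l$ be the value of $\bar\rho$ across a path of length $l$ with independent bushes at its interior vertices. Cutting the path into blocks of length $m$ gives

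$$\bar\rho_l\le m+\sum_{1\le i\le(l-1)/m}\xi_i,\tag{3}$$

where the $\xi_i\in[0,m]$ are independent copies of $\rho_{\mathcal C_m}(s_0,s_m)$. By monotonicity, $\mathbb E\bar\rho_l\ge l\psi(l)$.

**Lemma 11.** Let $1\le m\le N$. Let $T$ be one of the following: $\mathcal C_{2N}$; either of $A,B$ under $Q^0_{\mathbf t}$ with $|\mathbf t|\le N^2$; or $T_n$ with $N=\lfloor\sqrt n\rfloor$. With probability $1-O(N^{-8})$,

$$\bar\rho(u,v)\le2\psi(m)d_T(u,v)+Cm\lambda^2\qquad\text{for all }u,v\in T.$$

*Proof.* Since $\mathbb Ee^{\xi_i/m}\le e^{2\psi(m)}$, (3) gives

$$\mathbb P\big(\bar\rho_l>2\psi(m)l+m+m\lambda^2\big)\le e^{-\lambda^2}.$$

By many-to-one, the expected number of ancestral paths violating this bound in the first $N^{10}$ generations of a GW tree is $O(N^{20}e^{-\lambda^2})$. Every path is a union of two ancestral paths. Dividing by $cn^{-3/2}$ proves the claim for $T_n$.

In the other cases, the expected number of attached GW trees is $O(N^2)$. All have height at most $N^{10}$, except with probability $O(N^{-8})$. Every path splits into boundedly many pieces, each of which is a single edge, an ancestral path in an attached tree, or a skeleton path with bushes at its interior vertices. Take a union bound and use subadditivity. ∎

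Define the *defect*

$$\Theta=\rho_A(s_0,o)+\rho_B(o,s_{2N})-\rho_{\mathcal C_{2N}}(s_0,s_{2N})\in[0,2N].$$

It satisfies

$$\mathbb E\Theta=2N\big(\psi(N)-\psi(2N)\big).\tag{4}$$

Let $L$ be the largest tree distance of a collision in $A\times B$. On the event of Lemma 11,

$$\Theta\le C\big(\psi(m)(L\wedge N)+m\lambda^2\big).\tag{5}$$

For $L\le N$ this follows from Lemma 4 with $u=v=o$. For $L>N$, bound the first two terms of $\Theta$ directly.

Summing Corollary 8 over dyadic scales gives, for $\lambda^{-1}\le\zeta\le1$,

$$\mathbb E[L;L\le\zeta N]\le C\zeta N/\lambda,\qquad\mathbb P(L>N/\zeta)\le C\zeta/\lambda.\tag{6}$$

**Proposition 12.** Uniformly for $N/\lambda\le l\le N\lambda$,

$$\psi(l)=\psi(N)\big(1+O(\lambda^{-1/2})\big),\qquad\mathbb E|\bar\rho_l-l\psi(N)|\le C\lambda^{-1/2}\,l\psi(N).\tag{7}$$

Each tree in Lemma 11 satisfies, with probability $1-O(N^{-8})$,

$$\bar\rho(u,v)\le3\psi(N)\big(d_T(u,v)+N\lambda^{-2}\big)\qquad\text{for all }u,v.\tag{8}$$

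*Proof.* Put $x_k=\psi(2^k)$ and $g_k=\lceil k^{1/3}\rceil$. Apply (4)–(6) with $N=2^k$ and $m=2^{k-g_k}$. Lemma 10 lets us absorb the additive errors, so

$$0\le x_k-x_{k+1}\le Cx_{k-g_k}/k.\tag{9}$$

There are arbitrarily large $k$ with $x_{k-2g_k}\le2x_k$. Otherwise iteration would give $x_k\le Ce^{-ck^{2/3}}$, contradicting Lemma 10. For such a $k$, monotonicity gives

$$x_{j-g_j}\le2x_j\qquad\text{for all }j\in[k-g_k,k).$$

Whenever this last property holds, (9) implies

$$x_k\ge(1-Ck^{-2/3})\,x_{k-g_k}.\tag{10}$$

If $k$ is large, the property therefore passes from $k$ to $k+1$. So (10) holds for all large $k$.

Now let $2^k\le N<2^{k+1}$, and keep $m=2^{k-g_k}$. Subadditivity gives

$$N\psi(N)\le N\psi(m)+m,\qquad2^{k+1}x_{k+1}\le N\psi(N)+(2^{k+1}-N)\psi(m)+m.$$

Thus $\psi(N)$, $\psi(m)$ and $x_k$ agree up to factors $1+O(\lambda^{-2/3})$. Together with (10) and Lemma 11, this proves the first part of (7), and (8).

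Finally, the right side of (3) has variance at most $lm$. It dominates $\bar\rho_l$, and both have mean $l\psi(N)(1+O(\lambda^{-1/2}))$. Since $m/l$ is smaller than any power of $\lambda^{-1}$, the second part of (7) follows. ∎

For $d\ge9$, the sequence $x_k$ is nonincreasing and bounded away from zero. This proves the last assertion of Theorem 1.

## 6. The exact defect in dimension eight

Let $d=8$, and put $\eta=\lambda^{-\vartheta}$ for a small constant $\vartheta\in(0,1)$. The symbol $\varepsilon$ denotes a quantity of the form

$$C\eta^{-C}\lambda^{-c},$$

where $c,C>0$ do not depend on $\vartheta$ but may change between occurrences. Square roots of such quantities, and their products with powers of $\eta^{-1}$, have the same form. Only finitely many occur below. We choose $\vartheta$ so small that all of them are $o(\eta)$.

The set $\mathcal W$ of *bulk types* is defined by

$$\eta N\le i,j\le(1-\eta)N,\qquad\eta N\le h,k\le N/\eta .$$

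Put $H=\lfloor N/\lambda^2\rfloor$. Counting types gives

$$\mathbb EJ_{\mathcal W}\le C\eta^{-C},\qquad\mathbb EJ_{\mathcal W^H\setminus\mathcal W}\le\varepsilon.\tag{11}$$

Write $\Delta(\mathbf t)=\Delta_\rho(i+j,h+k)$.

**Opening the loop.** Fix $\mathbf t\in\mathcal W$ and work under $Q_{\mathbf t}$. Identifying $u$ with $v$ gives an embedded graph $U$ with one cycle. Choose three disjoint arcs of $\lfloor\eta N/4\rfloor$ edges in the arm ending at $u$. For $q=1,2,3$, form a tree $U_q$ by deleting the edges and interior vertices of the $q$th arc, together with the bushes at those vertices. Then:

* any two vertices of $U$ lie together in some $U_q$, where $d_{U_q}\ge d_U$;
* by (1), the embedded tree $U_q$ has density at most $C\eta^{-8}$ with respect to the same random tree with independent increments.

### 6.1 The effect of one loop

**Lemma 13.** For $\mathbf t\in\mathcal W$, the following hold with $Q_{\mathbf t}$-probability at least $1-\varepsilon$. Every collision in $A\times B$ has type within $\varepsilon N$ of $0$ or of $\mathbf t$, and

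$$|\Theta-\psi(N)\Delta(\mathbf t)|\le\varepsilon N\psi(N).$$

*Proof.* Apply Lemma 9, with size parameter $\lceil4N/\eta\rceil$, to each $U_q$. With probability at least $1-\varepsilon$, every collision $(u',v')$ then has $d_U(u',v')\le\varepsilon N$.

A path in $U$ from $A$ to $B$ passes through $o$ or through $u=v$, and these two points are at least $\eta N$ apart. So for a collision in $A\times B$, either both vertices are within tree distance $\varepsilon N$ of $o$, or they are within $\varepsilon N$ of $u$ and $v$ respectively. This proves the first claim.

By (1), each of $A$ and $B$ separately has density at most $C\eta^{-8}$ with respect to its $Q^0_{\mathbf t}$-law. Hence, with probability at least $1-\varepsilon$:

- both trees satisfy (8);
- both have $\Lambda\le\varepsilon N$, by Lemma 9;
- on each of the three legs of each skeleton, $\bar\rho$ is within $\varepsilon N\psi(N)$ of $\psi(N)$ times the length of the leg, by (7).

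By Corollary 5, the $\rho_A$-distances among $s_0,o,u$ equal $\psi(N)$ times the tree distances, up to $\varepsilon N\psi(N)$. The same holds in $B$ for $s_{2N},o,v$.

Apply Lemma 4 with $\delta=\varepsilon N\psi(N)$. Up to errors of this form, its two arguments are $\psi(N)(i+j)$ and $\psi(N)(h+k)$. ∎

### 6.2 The probability of a loop

The next result gives the sharp intersection probability. It also transfers estimates under $Q_{\mathbf t}$ to the event that an intersection occurs.

**Proposition 14.**

(a) Uniformly over $W\subset\mathcal W$,

$$\mathbb EJ_W-\varepsilon\le\kappa\lambda\,\mathbb P(J_W>0)\le\mathbb EJ_{W^H}+\varepsilon .$$

(b) If an event $F$ satisfies $\mathbb E[J_{\mathcal W}1_F]\le\varepsilon$, then $\mathbb P(F,\ J_{\mathcal W}>0)\le\varepsilon/\lambda$.

*Proof.* The upper bound in (a) follows from Proposition 7 and (11).

For $u'$ in a bush of $A$ with index $i\ge\eta N$, let $b(u')$ count the vertices of $B$ at position $X_{u'}$. Set $b(u')=0$ for other $u'$. Define

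$$\Phi(u)=\mathbb E\Big[\sum_{u'\succeq u}b(u')\,\Big|\,\mathcal F_u\Big].$$

For a bulk collision, $\Phi(u)\ge\Gamma_H(u,v)$. We claim that

$$Q_{\mathbf t}[\Phi(u)]\le(1+\varepsilon)\kappa\lambda\qquad(\mathbf t\in\mathcal W).\tag{12}$$

Whether $(u,v)$ is a collision of type $\mathbf t$ is determined by $\mathcal F_u$. So the left side of (12) equals $Q_{\mathbf t}[\sum_{u'\succeq u}b(u')]$. Group the collisions counted here by the skeleton vertices $y\in A$ and $y'\in B$ from which their two members hang. Put $g=d_U(y,y')$. By opening the loop, a pair $(y,y')$ with $g\ge1$ contributes at most

$$C\eta^{-8}\sum_{s,t\ge0}(g+s+t)^{-4}\le C\eta^{-8}g^{-2}.$$

Pairs with $g\ge\eta N$ therefore contribute $O(\eta^{-12})$ in total.

Every relevant $y$ has $d_U(y,o)\ge\eta N$. So a pair with $g<\eta N$ has the form $(u_a,v_{a'})$ with $a+a'=g$. Those with $g>H$ contribute $O(\eta^{-8}\log\lambda)$.

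For $g\le H$, the local limit theorem shows that the $g$ bridge increments involved have density at most $1+\varepsilon$. These pairs contribute at most

$$(1+\varepsilon)\Big(\frac{\sigma^4}2\sum_{a,a'=1}^H\sum_{s,t\ge1}p_{a+a'+s+t}(0)+O(1)\Big)\le(1+\varepsilon)\kappa\lambda .$$

The $O(1)$ covers the terms in which one of the four indices is zero. This proves (12).

By Lemma 6, $\Phi(u)\ge(1-\varepsilon)\kappa\lambda$ with $Q_{\mathbf t}$-probability at least $1-\varepsilon$. Together with (12), this gives $Q_{\mathbf t}[(\Phi(u)-\kappa\lambda)_+]\le\varepsilon\lambda$. By Markov's inequality, there is a threshold $\Phi_*=(1+\varepsilon)\kappa\lambda$ such that

$$Q_{\mathbf t}(\Phi(u)>\Phi_*)\le\varepsilon\qquad(\mathbf t\in\mathcal W).\tag{13}$$

Fix $\theta\ge0$. Stop the exploration at the first $u$ for which $\Phi(u)\le\Phi_*$ and more than $\theta\lambda$ collisions with type in $W$ have been found, counting those at $u$. Stopping implies $J_W>\theta\lambda$.

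Consider the collisions strictly before the stop, or all collisions if there is no stop. Apart from at most $\theta\lambda1_{\{J_W>0\}}$ of them, they have $\Phi>\Phi_*$. Using (11) and (13), we get

$$\mathbb EJ_W\le\theta\lambda\,\mathbb P(J_W>0)+\varepsilon+\Phi_*\,\mathbb P(J_W>\theta\lambda).\tag{14}$$

Taking $\theta=0$ proves the lower bound in (a).

For $W=\mathcal W$, we know that $\kappa\lambda\,\mathbb P(J_{\mathcal W}>0)\le\mathbb EJ_{\mathcal W}+\varepsilon$. Combining this with (14) gives

$$\lambda\,\mathbb P(0<J_{\mathcal W}\le\theta\lambda)\le\varepsilon+C\eta^{-C}\theta.$$

Therefore

$$\lambda\,\mathbb P(F,\ J_{\mathcal W}>0)\le\varepsilon+C\eta^{-C}\theta+\theta^{-1}\mathbb E[J_{\mathcal W}1_F].$$

Take $\theta$ to be the square root of the bound assumed in (b). ∎

### 6.3 Proof of Theorem 1

By (5) and the choice of $m$ in Proposition 12, except with probability $O(N^{-8})$,

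$$\Theta\le C\psi(N)\big(L\wedge N+N\lambda^{-2}\big).\tag{15}$$

Since $\Theta\le2N$, the exceptional event is negligible below.

**Bulk collisions.** Let $\Delta^*$ be the maximum of $\Delta(\mathbf t)$ over the bulk collisions, and zero if there are none. Put $W_r=\{\mathbf t\in\mathcal W:\Delta(\mathbf t)>r\}$. For $r\ge0$,

$$\{\Delta^*>r\}=\{J_{W_r}>0\},\qquad (W_r)^H\subset W_{r-2H}\cup(\mathcal W^H\setminus\mathcal W).$$

Integrating Proposition 14(a) over $r\in[0,2N]$ gives

$$\kappa\lambda\,\mathbb E\Delta^*=\sum_{\mathbf t\in\mathcal W}w(\mathbf t)\Delta(\mathbf t)+O(\varepsilon N).$$

By Lemma 13, the event $F=\{|\Theta-\psi(N)\Delta^*|>\varepsilon N\psi(N)\}$ has $Q_{\mathbf t}$-probability at most $\varepsilon$ for every bulk type. So $\mathbb E[J_{\mathcal W}1_F]\le\varepsilon$. Proposition 14(b) and (15) now give

$$\frac{\lambda\,\mathbb E[\Theta;J_{\mathcal W}>0]}{N\psi(N)}=\frac1{\kappa N}\sum_{\mathbf t\in\mathcal W}w(\mathbf t)\Delta(\mathbf t)+O(\varepsilon).\tag{16}$$

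**Other collisions.** Put $\zeta=\eta^{1/8}$. By (6) and (15), the event $L\notin[\zeta N,N/\zeta]$ contributes $O(\zeta N\psi(N)/\lambda)$ to $\mathbb E\Theta$.

If a non-bulk type has $|\mathbf t|\in[\zeta N,N/\zeta]$, then one of $i,j,h,k,N-i,N-j$ is less than $\eta N$. These types have total weight at most $C\eta\zeta^{-7}=C\zeta$, even after enlargement by $\sqrt N$. Those with $\min(h,k)\le\sqrt N$ have total weight $o(\zeta/\lambda)$. Apply Proposition 7 to the others, with $\lfloor\sqrt N\rfloor$ in place of $H$. A collision of one of these non-bulk types thus has probability $O(\zeta/\lambda)$. Hence

$$\mathbb E[\Theta;J_{\mathcal W}=0]\le C\zeta N\psi(N)/\lambda.\tag{17}$$

**The constant.** By the local limit theorem, the right side of (16) is a Riemann sum for

$$I_\rho=12\int_{[0,1]^2}di\,dj\int_{[0,\infty)^2}dh\,dk\ \frac{\Delta_\rho(i+j,h+k)}{(i+j+h+k)^4}.$$

Parity cancels the factor 2 in the local limit theorem, and $\sigma^4c_8/\kappa=12$. The discretization error is $O(\varepsilon)$. The non-bulk part of the integral is $O(\zeta)$, by $\Delta_\rho(\alpha,\beta)\le\alpha$ and the same division into ranges as above.

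Substitute $\alpha=i+j$ and $h+k=\alpha t$. Then

$$I_\rho=\int_0^2\frac{\min(\alpha,2-\alpha)}\alpha\,d\alpha\ \cdot\ 12\int_0^\infty\frac{t\,\Delta_\rho(1,t)}{(1+t)^4}\,dt=2\gamma_\rho\log2,$$

because

$$12\int_0^1\frac{t(1-t)}{(1+t)^4}dt=\frac12,\qquad12\int_0^\infty\frac{t\,dt}{(1+t)^5}=1,\qquad12\int_0^\infty\frac{t\,dt}{(1+t)^4}=2 .$$

Combining (4), (16) and (17) at $N=2^k$ yields

$$\frac{\psi(2^{k+1})}{\psi(2^k)}=1-\frac{\gamma_\rho}k+O(k^{-1-c}).$$

Take logarithms, sum over $k$, and use (7) to interpolate. This proves the asymptotics of $\psi_\rho$.

Finally, let $N'=\lceil N\lambda^3\rceil$. All but at most $2N$ spine edges of $\mathcal C_{N'}$ play the role of $\{s_{N-1},s_N\}$ in a copy of $\mathcal C_{2N}$ contained in $\mathcal C_{N'}$. With Lemma 10, this gives

$$\psi_{\mathsf K}(N')-2\lambda^{-3}\le q_N\le\psi_{\mathsf K}(N).$$

So $q_N\sim c_{\mathsf K}\lambda^{-2}$. ∎

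## 7. Conditioned trees and the walk

Let $d\ge8$ and $N=\lfloor\sqrt n\rfloor$. List the vertices of $T_n$ in depth-first order as $v_0,\dots,v_{n-1}$. Let $\mathbf e$ be a normalized Brownian excursion, $\mathcal T$ the real tree it codes, and $[t]\in\mathcal T$ the point coded by $t\in[0,1]$. Let $\phi:\mathcal T\to\mathbb R^d$ be the Brownian embedding. Then $B^{\rm ISE}$ is the image under $\phi$ of Brownian motion on $\mathcal T$ with its mass measure.

We use four published results.

* **(A)** For some constants $a_1,a_2>0$, the process $(n^{-1/2}d_{T_n}(v_0,v_{\lfloor nt\rfloor}),\,n^{-1/4}X_{v_{\lfloor nt\rfloor}})_t$ converges in law, uniformly, to $(a_1\mathbf e_t,\,a_2\phi([t]))_t$. See [10], and [5] for the $\mathbb R^d$ setting.
* **(B)** For $d\ge8$, the map $\phi$ is almost surely injective [5, Proposition 3.5].
* **(C)** The expected number of pairs at distance $l\ge1$ in $T_n$ is at most $Cnl$ [9].
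* **(D)** Suppose that random compact rooted resistance metric spaces, with finite measures of full support and continuous maps to $\mathbb R^d$, converge in law to such a space in the spatial Gromov–Hausdorff–Prokhorov topology. Then the images of the associated processes converge under the annealed law. This is the compact case of [6, Theorem 7.2].

### Proof of Theorem 2

By (A) and (B), $\Lambda(T_n)/N\to0$ in probability. Indeed, under a Skorokhod coupling, collisions at tree distance at least $\epsilon N$ would have a subsequential limit contradicting injectivity.

By (8) and Corollary 5, the following hold uniformly, up to errors that are $o(N\psi(N))$ in probability: $\rho_{T_n}$ equals $\bar\rho$, and it is additive along paths. It therefore suffices to prove the theorem when $u$ is the root $v_0$.

Fix $\epsilon,\delta>0$. Call a vertex $y$ a *checkpoint* if its depth $l\le N/\epsilon$ is a positive multiple of $\lceil\epsilon N\rceil$ and its subtree has at least $\delta n$ vertices. Call it *bad* if also $|\bar\rho(v_0,y)-l\psi(N)|>\epsilon N\psi(N)$.

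In the many-to-one formula, the subtree of $y$ is independent of the rest of the tree. It has any prescribed size of at least $\delta n$ with probability at most $C(\delta n)^{-3/2}$. So the expected number of bad checkpoints of $T_n$ at depth $l$ is at most

$$C\delta^{-3/2}\,\mathbb P\big(|\bar\rho_l-l\psi(N)|>\epsilon N\psi(N)\big).$$

This tends to zero by (7), and there are at most $\epsilon^{-2}$ depths to consider.

By (A) and the uniform continuity of $\mathbf e$, the following has probability tending to one as $n\to\infty$ and then $\delta\to0$: every vertex whose subtree has height at least $\epsilon N$ has at least $\delta n$ descendants. On this event, if $T_n$ has height at most $N/\epsilon$, every vertex is within $2\lceil\epsilon N\rceil$ of a checkpoint or of the root. If no checkpoint is bad, (8) then gives

$$\max_y|\rho_{T_n}(v_0,y)-\psi(N)d_{T_n}(v_0,y)|\le(C\epsilon+o(1))N\psi(N).$$

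The height of $T_n$ divided by $N$ is tight. Let $\epsilon\to0$. ∎

### The degree measure

For a non-root vertex $y$, let $e_y$ be the image of the edge joining $y$ to its parent. Put $\omega(y)=1/\#\{y':e_{y'}=e_y\}$. The degree measure of the trace is

$$\sum_{y\ne v_0}\omega(y)\big(\delta_{X_y}+\delta_{X_{\mathrm{parent}(y)}}\big).\tag{18}$$

The next lemma is an edge version of the law of large numbers of Le Gall and Lin [13].

**Lemma 15.** There is $\nu>0$ such that $n^{-1}\max_{k<n}\big|\sum_{i=1}^k\omega(v_i)-\nu k\big|\to0$ in $L^1$.

*Proof.* Define $\omega_r$ like $\omega$, counting only those $y'$ within tree distance $r$ of $y$. By (C),

$$\mathbb E\sum_y|\omega(y)-\omega_r(y)|\le Cn\sum_{l>r}l^{1-d/2}\le Cnr^{-2}.$$

The value $\omega_r(y)$ is determined by the embedded subtree of the $(r+1)$th ancestor of $y$.

Fix $M$. If the subtree of $v_i$ has at most $M$ vertices, let $F_i$ be the sum of $\omega_r(y)$ over its generation $r+1$. Otherwise put $F_i=0$.

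The offspring numbers and increments of $T_n$, in depth-first order, form an i.i.d. sequence conditioned on an event of probability at least $cn^{-3/2}$. Each $F_i$ is a fixed bounded function of $M$ consecutive terms. Hoeffding's inequality in residue classes modulo $M$ gives exponential concentration, which survives the conditioning. So the partial sums of the $F_i$ are uniformly within $o(n)$ of a linear function, in $L^1$.

Apply the same argument with $1$ in place of $\omega_r$. The proportion of vertices counted in some $F_i$ tends to $\mathbb E[Z_{r+1};|T|\le M]$, where $Z_{r+1}$ is the size of generation $r+1$ of a GW tree $T$. This tends to $1$ as $M\to\infty$. The partial sums of $F_i$ and of $\omega_r(v_i)$ differ by at most $M$ plus the number of uncounted vertices.

Thus for each $\epsilon>0$ there is $\nu_\epsilon$ with

$$\limsup_n\,n^{-1}\,\mathbb E\max_k\Big|\sum_{i=1}^k\omega(v_i)-\nu_\epsilon k\Big|\le\epsilon.$$

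Then $|\nu_\epsilon-\nu_{\epsilon'}|\le\epsilon+\epsilon'$, so $\nu_\epsilon$ has a limit $\nu$. Finally, $\mathbb E\sum_y1/\omega(y)\le Cn$ by (C), so Cauchy–Schwarz gives $\nu>0$. ∎

### Proof of Theorem 3

Equip the trace of $T_n$ with the metric $\mathsf R/(a_1\sqrt n\,\psi_{\mathsf R}(N))$, the degree measure divided by $2\nu n$, the root $0$, and the map $x\mapsto n^{-1/4}x$. Use a Skorokhod coupling in (A), and pair $X_{v_{\lfloor nt\rfloor}}$ with $[t]$ for $0\le t<1$.

By Theorem 2, the distortion of this correspondence tends to zero in probability. By (A), the two spatial maps agree asymptotically on it. By (18) and Lemma 15, so do the measures, since neighbouring vertices are at rescaled distance $o(1)$. The trace therefore converges in the spatial Gromov–Hausdorff–Prokhorov topology to $\mathcal T$, with its mass measure and the map $a_2\phi$.

The process associated with the rescaled trace is the rate-one continuous-time simple random walk, sped up by the factor

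$$2\nu a_1\,n^{3/2}\psi_{\mathsf R}(N).$$

By Theorem 1, this factor is asymptotic to a positive constant times $t_n$. Result (D) gives the stated limit for the continuous-time walk. The limit is continuous, so the law of large numbers for the Poisson clock gives the same locally uniform limit in discrete time. ∎
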